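# A Subspace Theorem for logarithms on commutative algebraic groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend Schmidt's Subspace Theorem to linear forms whose coefficients are logarithms, complex or $p$-adic, of algebraic points on an arbitrary commutative algebraic group. This gives linear independence measures with the best possible exponent for abelian integrals on curves of any genus. It also shows that $(\pi,\log a_1,\dots,\log a_n)$ is not very well multiplicatively approximable, for multiplicatively independent positive rationals $a_j$, and that every nonzero real algebraic multiple of $\pi$ has irrationality exponent $2$. For vector groups, the argument is a new proof of the Schmidt–Schlickewei theorem.

## 1. Introduction

### 1.1 Previous results

The classical irrational periods are expected to be approximable like almost all real numbers. In particular, their irrationality exponent $\mu$ should be $2$.

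Explicit constructions give finite but larger bounds. Niedbala Giraudin [NG] proved $\mu(\zeta(2))<5.0193784$ and deduced $\mu(\pi\sqrt d)<10.0387568$. The first bound has since been lowered to $4.62675$ [Le], and $4.533$ is announced in [Z5]. For periods of $1$-forms, the theory of Baker and Wüstholz [Wü, HK, Ga] bounds a nonzero linear form of height $H$ from below by $H^{-C}$. The constant $C$ is effective, but it is large and depends on the heights of the points.

Optimal exponents have been obtained since September 2026, for tori and for elliptic curves with complex multiplication (CM).

- OpenAI [OA] proved $\mu(\pi)=2$, and Yu [Yu] obtained Ridout-type refinements.
- Liu, Jiang and Zhang [LJZ] proved $\mu(\log a)=2$ for positive rational $a\ne1$.
- G. Chudnovsky proved $\mu(\pi\sqrt d)=2$, with bounds depending on the degree for other algebraic multiples [C1]. He also obtained the best possible exponent for linear forms in $1$ and logarithms of rationals [C4]. Logarithms of algebraic numbers are treated in [C3, CC2].
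- The lemniscate period has exponent $2$ [C2]. Further CM periods are studied in [CC1].

We prove one theorem for all commutative algebraic groups, all number fields, and several linear forms at several places.

### 1.2 The main theorem

Let $F$ be a number field. For a place $v$, let $\mathbb C_v$ be the completed algebraic closure of $F_v$, with $|\cdot|_v$ extending the usual absolute value of $\mathbb R$ or $\mathbb Q_p$. Let $\|\cdot\|_v$ be the maximum norm and $n_v=[F_v:\mathbb Q_v]/[F:\mathbb Q]$. The height of a nonzero vector is $H(x)=e^{h(x)}=\prod_v\|x\|_v^{n_v}$.

Let $G$ be a connected commutative algebraic group over $F$ of dimension $d\ge1$, with Lie algebra $\mathfrak g\cong F^d$. Let $\Gamma\subset G(F)$ be a finitely generated subgroup. Put
$$N=\operatorname{rank}\Gamma+b(G),$$
where $b(G)$ is the rank of the period lattice of $G$. Thus $b(G)$ is the dimension of the maximal torus plus twice the dimension of the maximal abelian quotient.

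Let $T_v$ be the set of $\gamma\in\mathfrak g\otimes\mathbb C_v$ such that $\exp_v(a\gamma)\in\Gamma$ for some integer $a\geq1$. For finite $v$, the exponential is taken on a small ball around $0$. Then $T_v$ is a $\mathbb Q$-vector space of dimension at most $N$, with equality for archimedean $v$.

**Theorem 1.** *Let $S$ be a finite set of places. For $v\in S$ let $\gamma_{v,1},\dots,\gamma_{v,r_v}\in T_v$ be linearly independent over $\mathbb Q$. Let $\varepsilon>0$. There are a number $H_0$ and finitely many nonzero connected algebraic subgroups of $G_{\bar F}$ with the following property. Every nonzero linear form $\eta:\mathfrak g\to F$ with $H(\eta)\ge H_0$ and*
$$\prod_{v\in S}\prod_{j=1}^{r_v}\left(\frac{|\eta(\gamma_{v,j})|_v}{\|\eta\|_v}\right)^{n_v}\le H(\eta)^{-N-\varepsilon}\tag{1}$$
*vanishes on the Lie algebra of one of these subgroups.*

If $G$ is the universal vector extension of a $1$-motive, then $d=N$ and $\eta(\gamma)$ is the period pairing. The statement then has exactly the shape of Schmidt's theorem, with periods as coefficients.

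### 1.3 Consequences

**Corollary 2.** *Let $v$ be any place, $\gamma\in T_v$ and $\varepsilon>0$. There is $c>0$ such that $\eta(\gamma)\neq0$ implies*
$$\bigl(|\eta(\gamma)|_v/\|\eta\|_v\bigr)^{n_v}\ge c\,H(\eta)^{-N-\varepsilon}.$$

For forms $b_0+b_1\log a_1+\dots+b_n\log a_n$ over $F$, complex or $p$-adic, take $G=\mathbb G_a\times\mathbb G_m^n$ and $\Gamma=\mathbb Z\cdot(1,a_1,\dots,a_n)$. Then $N=n+1$.

**Corollary 3 (abelian integrals).** *Let $X$ be a smooth geometrically connected curve over $\mathbb Q$, and let $n=\operatorname{rank}H_1(X(\mathbb C),\mathbb Z)$. Let $\omega_1,\dots,\omega_k$ be regular $1$-forms on $X$ over $\mathbb Q$, and let $\gamma$ be a path in $X(\mathbb C)$ with rational endpoints. For each $\varepsilon>0$ there is $c>0$ such that every nonzero number*
$$I=b_0+\sum_{j=1}^k b_j\int_\gamma\omega_j\qquad(b_j\in\mathbb Z,\ |b_j|\le B)$$
*satisfies $|I|\ge cB^{-n-\varepsilon}$. If $\gamma$ is closed and $b_0=0$, then $|I|\ge cB^{-(n-1)-\varepsilon}$.*

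For affine $X$ one can take $k=n$ forms giving a basis of de Rham cohomology. By Dirichlet's theorem, both exponents are then best possible whenever the numbers involved are real and linearly independent over $\mathbb Q$. In particular, $N$ cannot be lowered in Theorem 1 in general.

For example, take $X:y^2=x(1-x)(1-tx)$ with rational $0<t<1$, so that $n=2$. The complete elliptic integrals
$$\mathbf K=\int_0^1\frac{dx}{2y},\qquad \mathbf E=\int_0^1\frac{(1-tx)\,dx}{2y}$$
are halves of integrals over a closed path. The numbers $1,\mathbf K,\mathbf E$ are linearly independent over $\mathbb Q$ [Sc]. So, with or without CM,
$$\mu(\mathbf E/\mathbf K)=2,\qquad |b_0+b_1\mathbf K+b_2\mathbf E|\ge cB^{-2-\varepsilon}\quad\text{for }(b_0,b_1,b_2)\ne0 .$$

Write $\langle x\rangle$ for the distance from $x$ to $\mathbb Z$.

**Corollary 4.** *Let $a_1,\dots,a_n$ be multiplicatively independent positive rationals. Put $\lambda_0=\pi$ and $\lambda_j=\log a_j$. For every $\varepsilon>0$, each of the inequalities*
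$$\prod_{j=0}^n\langle q\lambda_j\rangle<q^{-1-\varepsilon},\qquad \Bigl\langle\sum_{j=0}^n b_j\lambda_j\Bigr\rangle<\prod_{j=0}^n\max(1,|b_j|)^{-1-\varepsilon}$$
*has only finitely many solutions in integers $q\ge1$, respectively $b_0,\dots,b_n$.*

**Corollary 5.** *For every nonzero real algebraic number $\xi$, one has $\mu(\xi\pi)=2$.*

To my knowledge, Theorem 1 and these corollaries are new beyond the special cases in §1.1. They have two limitations. The constants $H_0$ and $c$ are ineffective. Also, $\zeta(2)$ is a product of two logarithms and is not covered: we do not improve the bound for $\mu(\zeta(2))$.

### 1.4 Method and credit

The architecture of the proof comes from [OA]. It consists of weighted simplices with separated weights, interpolation deduced from an inequality on curves, truncated logarithms, and two estimates for one determinant.

Adjoining an additive factor that carries $\eta$ is a device of Hirata-Kohno [HK]. Passing to algebraic local parameters is a device of Chudnovsky, used in [Ga]. Counting translates of a logarithmic curve at every embedding appears in [C3].

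We add three things.

1. An interpolation theorem valid on every $G$, whose only obstructions are finitely many subgroups (§3).
2. The use of $K^N$ division points of $\Gamma$ as centres. They have small height. If $k$ of the forms in (1) are small at $v$, these centres lie near only $O(K^{N-k})$ leaves.
3. A nested Schwarz lemma, which adds up the gains from forms of different sizes (§4.3).

## 2. Preparations

### 2.1 Reductions

Replacing $F$ by a finite extension, and $S$ by the places above it with the same vectors $\gamma_{v,j}$, changes neither side of (1). Replacing $\Gamma$ by a subgroup of finite index changes neither $N$ nor $T_v$. So we assume that $\Gamma$ is free with basis $g_1,\dots,g_n$, and that $G$ is an extension over $F$ of an abelian variety $A$ by a product of copies of $\mathbb G_a$ and $\mathbb G_m$. We may also assume that $S$ is nonempty and that all $r_v\geq1$.

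Choose $C_0\ge1$ with $|\eta(\gamma_{v,j})|_v\le C_0\|\eta\|_v$ for all $\eta,v,j$. For a solution of (1) with $H(\eta)>1$, write
$$|\eta(\gamma_{v,j})|_v=C_0\|\eta\|_vH(\eta)^{-x_{v,j}},\qquad x_{v,j}\in[0,\infty].$$
Then $\sum n_vx_{v,j}\ge N+\varepsilon$. Decrease the $x_{v,j}$ until equality holds, and round them down to a fixed fine grid. This shows that $\eta$ satisfies one of finitely many systems
$$|\eta(\gamma_{v,j})|_v\le C_0\|\eta\|_vH(\eta)^{-c_{v,j}},\qquad c_{v,j}\ge0,\qquad \bar c:=\sum_{v,j}n_vc_{v,j}>N.\tag{2}$$
It suffices to treat one such system. We number the vectors so that $c_{v,1}\ge\dots\ge c_{v,r_v}$.

Fix a prime $\ell$ lying below no finite place of $S$. From now on, $C$ denotes constants that depend only on the data fixed in this section. They never depend on the later parameters $m,K,\eta_i,L$.

### 2.2 Local expansions

We use Serre's compactification [Se1, §1]. It is a smooth projective variety $\bar G$, containing $G$ as a dense open subset, with the following properties.

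- Translation extends to an action $\bar G\times G\to\bar G$. The maps $[\ell]$ and $G\to A$ extend to $\bar G$.
- The boundary is a sum $Y_{\rm add}+Y_{\rm mult}$ of translation-invariant divisors, with $[\ell]^*Y_{\rm add}=Y_{\rm add}$ and $[\ell]^*Y_{\rm mult}=\ell Y_{\rm mult}$.
- Some positive combination of the boundary and the pull-back of a symmetric ample divisor on $A$ is very ample.

Fix the resulting embedding $\bar G\subset\mathbb P^\nu$. The invariant vector fields $\partial_1,\dots,\partial_d$ given by the basis of $\mathfrak g$ are regular on $\bar G$.

Let $z=(z_1,\dots,z_d)$ be the coordinates on $\mathfrak g$. Choose algebraic local parameters $\tau=(\tau_1,\dots,\tau_d)$ at $0\in G$, defined over $F$, with $\tau(\exp z)=z+O(z^2)$. Let $z=\lambda(\tau)=\sum_{k\ge1}\lambda^{(k)}(\tau)$ be the inverse series, split into homogeneous parts.

**Lemma 6.** *There are numbers $\kappa_v\ge1$, equal to $1$ for almost all $v$, and a number $0<\rho\le1$, with the following properties.*

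(a) *The coefficients of $k\lambda^{(k)}$ have $v$-adic absolute value at most $\kappa_v^k$.*

(b) *Let $p\in G(\mathbb C_v)$ have homogeneous coordinates $x$ with $\|x\|_v=1$. Then the formal point $p+\exp\lambda(\tau)$ has homogeneous coordinates $\sum_s x^{(s)}\tau^s$ with $x^{(0)}=x$ and $\|x^{(s)}\|_v\le\kappa_v^{|s|}$.*

(c) *For $v\in S$, the map $\exp_v$ is defined and injective on $\|z\|_v\le4\rho$. For every $p\in G(\mathbb C_v)$, the point $p+\exp_vz$ has homogeneous coordinates $\Theta_p(z)$ that are analytic on this polydisc and satisfy $\frac12\le\|\Theta_p(z)\|_v\le2$.*

*Proof.* By Eisenstein's theorem, any finitely many rational functions over $F$ that are regular at $0$ have coefficients of $\tau^s$ bounded by $\kappa_v^{|s|}$ for $s\neq 0$, with $\kappa_v$ as stated.

The forms $d\lambda_a$ are the algebraic invariant differentials. So $\sum_b\tau_b\,\partial\lambda_a/\partial\tau_b=\sum_kk\lambda_a^{(k)}$ is such a function. This gives (a).

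Near each point of $\bar G\times\{0\}$, the action is given by a tuple $Q(x;g)$ of forms of equal degree in $x$, whose coefficients are functions of $g$ regular at $0$. By irreducibility, the tuple represents the action wherever it is defined and nonzero. Choose finitely many such tuples for which the $Q(x;0)$ have no common zero on $\bar G$.

By the Nullstellensatz, if $\|x\|_v=1$, one of them satisfies $Q(x;0)=tx$ with $|t|_v\ge1/\kappa'_v$. Here $\kappa'_v$ is independent of $x$ and equals $1$ for almost all $v$. Expand $Q(x;g)/t$ in $\tau$ and enlarge $\kappa_v$. This gives (b).

For (c), take $\Theta_p(z)=Q(x;\exp_vz)/t$. By (b), it is within $\frac12$ of $x$ on a polydisc independent of $p$. ∎

Multiplying the $\gamma_{v,j}$ by positive integers only changes $C_0$ in (2). We therefore assume that $\exp_v\gamma_{v,j}\in\Gamma$, and that $\|\gamma_{v,j}\|_v\le\rho$ when $v$ is finite.

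### 2.3 Division points

For $K$ a power of $\ell$, put
$$\Sigma_K=\Bigl\{p\in G(\bar F):\ Kp=\sum_a j_ag_a\ \text{ with integers }0\le j_a<K\Bigr\}.$$
The group $G(\bar F)$ is divisible and has $K^{b(G)}$ points of $K$-torsion. Hence $|\Sigma_K|=K^N$.

**Lemma 7.** *Let $K=\ell^k>1$.*

(a) *Every $p\in\Sigma_K$ has $h(p)\le C\log K$.*

(b) *Let $v\in S$, and fix any $F$-embedding $\bar F\to\mathbb C_v$. There is a set $\mathcal P\subset\Sigma_K$ with $|\mathcal P|\le CK^{N-r_v}$ such that every $p\in\Sigma_K$ can be written*
$$p=p_0+\exp_vz_p,\qquad p_0\in\mathcal P,\qquad z_p=K^{-1}\sum_jt_j\gamma_{v,j},$$
*with integers $-K<t_j<K$ and $\|z_p\|_v\le\rho$.*

*Proof.* (a) Remove the leading base-$\ell$ digit of each $j_a$. This gives $p'=\ell p-e\in\Sigma_{K/\ell}$, where $e=\sum e_ag_a$ and $0\le e_a<\ell$. Functoriality of heights under the finitely many morphisms $x\mapsto\ell x-e$ of $\bar G$ gives
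$$h_{Y_{\rm add}}(p')=h_{Y_{\rm add}}(p)+O(1),\qquad h_{Y_{\rm mult}}(p')=\ell\, h_{Y_{\rm mult}}(p)+O(1).$$
Since $\Sigma_1=\{0\}$, both heights of $p$ are $O(k)$. The Néron–Tate norm of the image of $p$ in $A$ is at most the sum of the norms of the images of the $g_a$. This proves (a).

(b) Fix $0<\epsilon\le1$ such that $\|K^{-1}\sum t_j\gamma_{v,j}\|_v\le\rho$ for all $K$ and all integers $-\epsilon K<t_j<\epsilon K$. For finite $v$ we can take $\epsilon=1$, because $K$ is a $v$-adic unit. The set
$$\mathcal B=\Bigl\{\exp_v\Bigl(K^{-1}\sum t_j\gamma_{v,j}\Bigr):0\le t_j<\epsilon K\Bigr\}$$
has at least $(\epsilon K)^{r_v}$ elements, by linear independence and Lemma 6(c).

Every $x\in\Sigma_K+\mathcal B$ satisfies $Kx=\sum j_ag_a$ with $|j_a|\le CK$. Thus $|\Sigma_K+\mathcal B|\le CK^N$.

We now use Ruzsa's covering argument. Choose $\mathcal P\subset\Sigma_K$ maximal such that the sets $p_0+\mathcal B$, $p_0\in\mathcal P$, are disjoint. Then $|\mathcal P|\le CK^{N-r_v}$, and maximality gives $\Sigma_K\subset\mathcal P+\mathcal B-\mathcal B$. ∎

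## 3. Interpolation

In this section we work over $\mathbb C\supset\bar F$. We are given:

- a finite set $\Sigma\subset G(\bar F)$;
- rational numbers $0<\theta,\delta<1$;
- positive integers $w=(w_1,\dots,w_m)$;
- linear forms $\boldsymbol\eta=(\eta_1,\dots,\eta_m)$ on $\mathfrak g$.

Let $X_1,\dots,X_m$ be the coordinates of $\mathbb A^m$. The *centres* are the points $(p,0)\in G\times\mathbb A^m$ with $p\in\Sigma$. Near a centre we use the coordinates $(z,u)$ given by
$$(z,u)\longmapsto(p+\exp z,\ \boldsymbol\eta(z)+u).$$
The *weight* of $z^su^\beta$ is $|s|/\delta+w\cdot\beta/\theta$. The *order* of a series is the least weight of its monomials. Let $\mathcal J_L$ be the quotient of $\mathbb C[[z,u]]$ by the ideal of series of order at least $L$.

For $\delta L\in\mathbb Z$, let $\mathcal V_L$ be the span of the monomials $x^aX^\alpha$ with $|a|=2\delta L$ and $w\cdot\alpha\le L$, where $x=(x_0,\dots,x_\nu)$. A *lift* at $p$ is a vector $\mathbf x_p(z)$ of power series, with $\mathbf x_p(0)\ne0$, giving homogeneous coordinates of $p+\exp z$. Two lifts differ by a unit. Consider the map
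$$\mathcal V_L\longrightarrow\bigoplus_{p\in\Sigma}\mathcal J_L,\qquad P\longmapsto\bigl(P(\mathbf x_p(z),\boldsymbol\eta(z)+u)\bigr)_p.\tag{3}$$

**Proposition 8.** *Suppose that*
$$(1+1/m)\,\theta\le1,\qquad 8(6m)^d\,|\Sigma|\,\theta^m\le1.\tag{4}$$
*There are a number $C_*\ge1$ and a finite set $\mathcal E$ of nonzero connected subgroups of $G_{\bar F}$, both independent of $w$ and $\boldsymbol\eta$, with the following property. Assume that*
$$w_i>C_*\,w_1\cdots w_{i-1}\qquad(1\le i\le m),\tag{5}$$
*and that no $\eta_i$ vanishes on the Lie algebra of a member of $\mathcal E$. Then (3) is surjective for all sufficiently large and divisible $L$.*

*Proof.* Put $\sigma=1/m$. Let $\mathcal C\subset G\times\mathbb A^m$ be a closed irreducible curve. Let $\tilde{\mathcal C}$ be its smooth projective model and $\mathrm{pr}:\tilde{\mathcal C}\to\bar G$ the projection. Define
$$\deg\mathcal C=2\delta\deg \mathrm{pr}^*\mathcal O(1)+\sum_{\mathfrak p\in\tilde{\mathcal C}}\max\Bigl(0,\max_i\frac{-\operatorname{ord}_{\mathfrak p}X_i}{w_i}\Bigr),$$
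$$\operatorname{mult}\mathcal C=\sum_{\mathfrak p\text{ above a centre}}\min\Bigl(\min_a\delta\operatorname{ord}_{\mathfrak p}z_a,\ \min_i\frac{\theta\operatorname{ord}_{\mathfrak p}u_i}{w_i}\Bigr).$$
Steps 1–5 prove that
$$\deg\mathcal C\ge(1+\sigma)\operatorname{mult}\mathcal C.\tag{6}$$
They also define $C_*$ and $\mathcal E$. Suppose that $\mathcal C$ violates (6).

**Step 1: $\mathcal C$ contains at least two centres.** It contains at least one. Suppose $(p,0)$ is the only one.

If $\mathrm{pr}$ is nonconstant, take a hyperplane through $p$ that does not contain its image. This gives $\deg\mathrm{pr}^*\mathcal O(1)\ge\delta^{-1}\operatorname{mult}\mathcal C$, so $\deg\mathcal C\ge2\operatorname{mult}\mathcal C$.

If $\mathrm{pr}$ is constant, then $u_i=X_i$ on $\mathcal C$. A nonconstant $X_i$ has at least $(w_i/\theta)\operatorname{mult}\mathcal C$ zeros and at most $w_i\deg\mathcal C$ poles. So $\deg\mathcal C\ge\theta^{-1}\operatorname{mult}\mathcal C$.

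In both cases (6) holds, a contradiction.

**Step 2: an auxiliary function.** Fix a centre $(p_1,0)$ on $\mathcal C$. Choose a linear form $x_*$ with no zero on $\Sigma$. Choose local parameters $y_1,\dots,y_d$ at $p_1$, each a linear form divided by $x_*$. Let $L$ be large and divisible.

The number of monomials $y^aX^\alpha$ with $|a|\le\sigma\delta L/2$ and $w\cdot\alpha\le L$ is asymptotic to
$$\frac{(\sigma\delta/2)^dL^{d+m}}{d!\,m!\prod w_i}.$$
The number of linear conditions for order at least $(1+2\sigma)L$ at all centres is asymptotic to
$$\frac{|\Sigma|\,\delta^d\theta^m(1+2\sigma)^{d+m}L^{d+m}}{(d+m)!\prod w_i}.$$
The second quantity divided by the first is at most $e^2(6m)^d|\Sigma|\theta^m<1$. So a nonzero combination $f$ of these monomials has order at least $(1+2\sigma)L$ at every centre. It is regular on $U=(G\setminus\{x_*=0\})\times\mathbb A^m$.

Consider the commuting vector fields
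$$\nabla_a=\partial_a+\sum_i\eta_i(\partial_a)\frac{\partial}{\partial X_i}\qquad\text{and}\qquad\frac{\partial}{\partial X_i}.$$
In the coordinates $(z,u)$ they are $\partial/\partial z_a$ and $\partial/\partial u_i$. They form the frame dual to the invariant forms $dz_a$ and $du_i=dX_i-\eta_i(dz)$. Give $\nabla^s\partial_X^\beta$ the *cost* $|s|/\delta+w\cdot\beta/\theta$.

Each $\nabla_a$ raises the power of $x_*$ in the denominator by at most one. So a derivative of $f$ of cost at most $\sigma L$ has the form
$$\sum_{w\cdot\alpha\le L}\frac{f_\alpha}{x_*^{2\delta L}}\,X^\alpha,\qquad f_\alpha\in H^0(\bar G,\mathcal O(2\delta L)).\tag{7}$$
It has order at least $(1+\sigma)L$ at every centre. On $\tilde{\mathcal C}$ it therefore has at most $L\deg\mathcal C$ poles and at least $(1+\sigma)L\operatorname{mult}\mathcal C$ zeros. Since (6) fails, it vanishes on $\mathcal C$.

On the other hand, $f$ has degree at most $\sigma\delta L/2$ in the local parameters $y$. Its lowest homogeneous part in $y$ shows that some $\nabla^sf$ of cost at most $\sigma L/2$ is not identically zero on $\{p_1\}\times\mathbb A^m$.

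**Step 3: a persistent component** (as in [Ph, OA]). Put $\epsilon_0=\sigma/(2(d+m))$. For $0\le t\le d+m$, let $\mathcal F_t$ be the set of derivatives of $f$ of cost at most $(\sigma/2+t\epsilon_0)L$. The zero sets of the $\mathcal F_t$ in $U$ decrease with $t$ and contain $\mathcal C\cap U$.

Choose nested irreducible components of these zero sets containing $\mathcal C\cap U$. Their dimensions lie between $1$ and $d+m-1$, so two consecutive ones coincide. We obtain a component $Z\supset\mathcal C\cap U$ of the zero set of some $\mathcal F_t$ such that all derivatives of cost at most $\epsilon_0L$ of members of $\mathcal F_t$ vanish on $Z$.

Let $B\subset G$ be the closure of the projection of $Z$. It contains $p_1$. By the end of Step 2, $Z$ does not contain $\{p_1\}\times\mathbb A^m$. Hence
$$\dim Z<\dim B+m.\tag{8}$$

**Step 4: some $du_i$ vanishes on $Z$.** Let $\Omega$ be the $\mathbb C(Z)$-space of rational $1$-forms on $Z$. Let $\Omega_0$ be the subspace spanned by the $dz_a$; it has dimension $k=\dim B$.

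Call $J\subset\{1,\dots,m\}$ *independent* if the $du_i$, $i\in J$, are linearly independent in $\Omega$. Call $J$ *basic* if they form a basis of $\Omega/\Omega_0$. Put $w^J=\prod_{i\in J}w_i$. We claim that
$$\deg B\cdot w^{J'}\le C_*\,w^J\qquad(J\text{ basic},\ J'\text{ independent}),\tag{9}$$
where $C_*\geq1$ depends only on $\bar G,m,\theta,\delta$.

Let $(\mathcal O,\mathfrak m)$ be the local ring of $U$ along $Z$. Let $c=\operatorname{codim}Z$, and let $\mathfrak l$ be the length of $\mathcal O/(\mathcal F_t)$. We bound $\mathfrak l$ from both sides.

*Lower bound.* After enlarging $J'$, we may assume that the $du_i$ with $i\in J'$, together with some of the $dz_a$, form a basis of $\Omega$. The frame fields $E_1,\dots,E_c$ dual to the remaining forms are generically transverse to $Z$. So there are $\phi_1,\dots,\phi_c\in\mathfrak m$ such that the matrix $(E_i\phi_j)$ is the identity modulo $\mathfrak m$.

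List the multi-indices $e_1,e_2,\dots$ for which $E^{e}$ has cost at most $\epsilon_0L$, in order of nondecreasing $|e|$. By Leibniz's rule, each set
$$\mathfrak a_j=\{g\in\mathcal O:\ E^{e_1}g,\dots,E^{e_j}g\in\mathfrak m\}$$
is an ideal, and it contains $\mathcal F_t$. Moreover $\phi^{e_j}\in\mathfrak a_{j-1}\setminus\mathfrak a_j$. So $\mathfrak l$ is at least the number of these multi-indices, which is at least the volume of the corresponding simplex:
$$\mathfrak l\ge\frac{(\epsilon_0L)^c\,\delta^d\theta^m}{c!\prod_{i\notin J'}w_i}.$$

*Upper bound.* On $\bar G\times(\mathbb P^1)^m$, let $\mathcal M,\mathcal M_1,\dots,\mathcal M_m$ be the hyperplane classes of the factors. By (7), the members of $\mathcal F_t$ are sections of
$$\mathcal L=2\delta L\,\mathcal M+\sum_i(L/w_i)\mathcal M_i .$$
Take $c$ general linear combinations of them. These form a system of parameters, hence a regular sequence, in $\mathcal O$. Intersect their divisors successively, discarding at each step the components that do not contain $Z$. At the end, $\bar Z$ has coefficient at least $\mathfrak l$. Discarding components can only decrease intersection numbers with nef classes. Therefore (cf. [Fa, §2])
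$$\mathfrak l\,\Bigl(\bar Z\cdot\mathcal M^k\prod_{i\in J}\mathcal M_i\Bigr)\le\mathcal L^c\,\mathcal M^k\prod_{i\in J}\mathcal M_i\le\frac{c!\,2^d\deg\bar G\cdot L^c}{\prod_{i\notin J}w_i}.$$
Since $J$ is basic, the map $Z\to B\times\mathbb A^J$ is dominant and generically finite. So the intersection number on the left is at least $\deg B$. Comparing the two bounds proves (9).

Suppose that $J\ne J'$ are both basic. Label them so that the largest index in their symmetric difference lies in $J'$. Then (5) gives $w^{J'}>C_*w^J$, contrary to (9). So there is a unique basic set $J$.

By (8), some index $i$ is not in $J$. Uniqueness of $J$ forces $du_i\in\Omega_0$. If $du_i\ne0$, then $J\cup\{i\}$ is independent, and (9) gives $w_i\le C_*$, contrary to (5). So $du_i=0$. Taking also $J'=J$ in (9), we conclude that
$$dX_i=\eta_i(dz)\ \text{ on }Z,\qquad\deg B\le C_*.\tag{10}$$

**Step 5: the exceptional subgroups.** Project $Z$ to $G\times\mathbb G_a$ using the coordinate $X_i$. The closures of the sets of sums of $j$ differences of image points are irreducible and increase with $j$. They stabilize to a connected algebraic subgroup $\tilde G$.

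By (10), the invariant form $dX_i-\eta_i(dz)$ pulls back to zero under the dominant map $Z^{2j}\to\tilde G$. So it vanishes on $\tilde G$. In particular $\tilde G$ does not contain the factor $\mathbb G_a$, and hence meets it trivially.

Thus $\tilde G$ is the graph of a homomorphism $\chi:G'\to\mathbb G_a$ with differential $\eta_i$. Here $G'$ is the connected subgroup generated by $B-B$. The form $\eta_i$ vanishes on the Lie algebra of $\ker\chi$. By Step 1, $\ker\chi$ contains a nonzero point $x\in\Sigma-\Sigma$.

*Case 1: $x$ has infinite order.* Then $\ker\chi$ contains the identity component of the Zariski closure of $\mathbb Zx$. As $x$ ranges over the nontorsion points of $\Sigma-\Sigma$, this gives finitely many nonzero groups. Put them in $\mathcal E$.

*Case 2: $x$ is torsion.* Let $\Lambda$ be the period lattice of $G$. Then $\Lambda'=\Lambda\cap\operatorname{Lie}G'$ is nonzero. We show that it contains a nonzero vector of norm at most $R_0$, where $R_0$ depends only on $\bar G$ and $C_*$ (cf. [BP]).

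The group $G'$ is the closure of the image of $B^{2d}$ under the fixed alternating-sum morphism $G^{2d}\to G$. Bézout's inequality, applied to the graph of this morphism, bounds $\deg G'$ in terms of $\deg B\le C_*$.

Give $G(\mathbb C)$ an invariant Hermitian metric. On the compact set $\mathcal K=\exp(\mathbb R\Lambda+\text{closed unit ball})$, it is comparable to the Fubini–Study metric. So Wirtinger's theorem gives $\operatorname{vol}(G'\cap\mathcal K)\le C\deg G'$.

Now $G'\cap\mathcal K$ contains the product of $\mathbb R\Lambda'/\Lambda'$ with the unit ball of the orthogonal complement of $\mathbb R\Lambda'$ in $\operatorname{Lie}G'$. So the covolume of $\Lambda'$ is bounded. Minkowski's theorem gives the required vector $\omega\in\Lambda'$.

Since $\chi$ kills torsion, $\ker\chi$ contains the infinite torsion group $\exp(\mathbb Q\omega)$. For each nonzero $\omega\in\Lambda$ of norm at most $R_0$, put in $\mathcal E$ the identity component of the Zariski closure of $\exp(\mathbb Q\omega)$.

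The set $\mathcal E$ is finite and independent of $w$, $\boldsymbol\eta$ and $\mathcal C$. Its members are defined over $\bar F$, because they come from closures of sets of algebraic points. In both cases $\eta_i$ vanishes on the Lie algebra of a member of $\mathcal E$. This contradiction proves (6).

**Step 6: surjectivity** (as in [OA, §2]). Choose an integer $R\ge1$ such that $\delta R$, $R/w_i$ and $\theta R/w_i$ are integers. Let $\mathcal X$ be the projective closure of $\mathbb A^m$, embedded by the monomials $X^\alpha$ with $w\cdot\alpha\le R$. On $\mathcal Y=\bar G\times\mathcal X$, take the very ample bundle $\mathcal A=\mathcal O(2\delta R)\boxtimes\mathcal O(1)$.

Let $\mathcal I$ be the ideal sheaf generated at each centre by the $z_a^{\delta R}$ and the $u_i^{\theta R/w_i}$, and trivial elsewhere. These formal ideals have finite colength, so they are algebraic. Let $\varphi:\mathcal Y'\to\mathcal Y$ be the blow-up of $\mathcal I$, with exceptional Cartier divisor $E$.

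On the strict transform of a curve $\mathcal C$ as above, $\varphi^*\mathcal A$ has degree $R\deg\mathcal C$ and $E$ has degree $R\operatorname{mult}\mathcal C$. Curves lying over the complement of $G\times\mathbb A^m$ miss $E$. On contracted curves, $-E$ has positive degree. So (6) shows that $\varphi^*\mathcal A-(1+\sigma)E$ is nef.

Since $\varphi^*\mathcal A-tE$ is ample for small rational $t>0$, the convex combination $\varphi^*\mathcal A-E$ is ample [La, Cor. 1.4.10]. For large $j$, [La, Lemma 5.4.24] and Serre vanishing give
$$H^1(\mathcal Y,\mathcal I^j\otimes\mathcal A^j)=H^1\bigl(\mathcal Y',\,j(\varphi^*\mathcal A-E)\bigr)=0.$$
Thus the sections of $\mathcal A^j$ surject onto the classes modulo $\mathcal I^j$. Every element of $\mathcal I^j$ has order at least $jR$. For large $j$, all sections of $\mathcal A^j$ come from $\mathcal V_{jR}$. Hence (3) is surjective for $L=jR$. ∎

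## 4. Proof of Theorem 1

### 4.1 The determinant

Choose real numbers $N<N_1<N_2<\bar c$, and a rational $\theta\in[\frac12,1)$ with
$$\theta\bar c>N_2.\tag{11}$$
For $1\le k\le N$ put $\theta_k=\theta^{1-k/N_2}<1$. Then
$$\theta_k-\theta\ge\frac{k\theta}{N_2}\log\frac1\theta\ge\frac{k\,\theta(1-\theta)}{N_2}.\tag{12}$$

For a large integer $m$, let $K$ be the largest power of $\ell$ not exceeding $\theta^{-m/N_1}$. Put
$$\delta=m^{-2},\qquad\Sigma=\Sigma_K,\qquad\epsilon_m=m^{3d}\sum_{k=1}^NK^{-k}(\theta_k/\theta)^m .$$
We have
$$|\Sigma|\,\theta^m\le\theta^{m(1-N/N_1)},\qquad K^{-k}(\theta_k/\theta)^m\le\ell^k\theta^{mk(1/N_1-1/N_2)}.$$
So (4) holds for large $m$. Also $\epsilon_m\to0$ and $\delta\log K\to0$ as $m\to\infty$.

Let $C_*$ and $\mathcal E$ be given by Proposition 8. We make the following assumption.

> $(*_m)$ System (2) has solutions of arbitrarily large height that vanish on the Lie algebra of no member of $\mathcal E$.

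It suffices to show that $(*_m)$ is false for some $m$.

Under $(*_m)$, choose such solutions $\eta_1,\dots,\eta_m$ successively, so that the integers $w_i=\lceil h(\eta_i)\rceil$ satisfy (5) and $w_1\ge1/\delta$. We now let $L\to\infty$ through the values allowed by Proposition 8, with everything else fixed. The symbol $o(1)$ refers to this limit.

Let $F'\supset F$ be a number field over which all points of $\Sigma$ are rational, and choose the lifts $\mathbf x_p$ over $F'$. The matrix of (3) has rows $(p,s,\beta)$, columns $(a,\alpha)$, and entries
$$[z^su^\beta]\ \ \mathbf x_p(z)^a\prod_i(\eta_i(z)+u_i)^{\alpha_i}.\tag{13}$$
Here $|s|\le\delta L$ and $|\alpha|\le L/w_1\le\delta L$.

Let $M$ be the number of rows, and put $\bar\beta=(ML)^{-1}\sum_{\rm rows}w\cdot\beta$. The volume and the centroid of a simplex give
$$M\sim\frac{K^N\delta^d\theta^mL^{d+m}}{(d+m)!\prod w_i},\qquad\bar\beta\le\theta,\qquad\bar\beta=\frac{\theta m}{m+d+1}+o(1).\tag{14}$$
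By Proposition 8, some $M$ columns give a nonzero minor $\Delta\in F'$. It has three properties.

(i) *$\Delta$ depends on the lifts only through the vectors $\mathbf x_p(0)$.* Indeed, multiplication by a unit with constant term $1$ is unipotent on $\mathcal J_L$.

(ii) *$\Delta$ is homogeneous of degree $2\delta LM/|\Sigma|$ in each $\mathbf x_p(0)$, and of degree $e_i=\sum_{\rm columns}\alpha_i-\sum_{\rm rows}\beta_i\ge0$ in $\eta_i$.* Indeed, (13) vanishes unless $\alpha\ge\beta$, and it is homogeneous of degree $\alpha_i-\beta_i$ in $\eta_i$.

(iii) *Put $k_i=\lceil\delta w_i/\theta\rceil$ and $\lambda^{\le k_i}=\sum_{k\le k_i}\lambda^{(k)}$. Then $\Delta$ is unchanged if (13) is replaced by*
$$[\tau^su^\beta]\ \ \mathbf x_p(\lambda(\tau))^a\prod_i\bigl(\eta_i(\lambda^{\le k_i}(\tau))+u_i\bigr)^{\alpha_i}.\tag{15}$$
Indeed, give $\tau$ the weight of $z$. The substitution $z\mapsto\lambda(\tau)$, $u_i\mapsto u_i-\eta_i(\lambda-\lambda^{\le k_i})$ changes each variable by terms of strictly larger weight. So it is unipotent on $\mathcal J_L$.

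For a place $v$ of $F'$, let $\Delta_v$ be the value of $|\Delta|_v$ after all $\mathbf x_p(0)$ and all $\eta_i$ have been rescaled to have $v$-adic norm $1$. We have $\sum e_ih(\eta_i)\le\sum e_iw_i\le ML(1-\bar\beta)$. So the product formula, (ii) and Lemma 7(a) give
$$\sum_vn_v\log\Delta_v\ge-ML\,\bigl(1-\bar\beta+C\delta\log K\bigr).\tag{16}$$

### 4.2 Places not above $S$

**Lemma 9.** *The places of $F'$ not above $S$ contribute at most $(C\delta+o(1))ML$ to the sum in (16).*

*Proof.* At each place, use (15) with the lifts of Lemma 6(b). This is allowed by (i) and (iii). Put $D_i=\operatorname{lcm}(1,\dots,k_i)$, so that $\log D_i\le2k_i\le6\delta w_i$.

For finite $v$, use the submultiplicative norm $\sup|f_{s,\beta}|_v\kappa_v^{-|s|}$ on series $\sum f_{s,\beta}\tau^su^\beta$. The coordinates of the lift have norm at most $1$. By Lemma 6(a), $\eta_i(\lambda^{\le k_i})+u_i$ has norm at most $|D_i|_v^{-1}$. So the entry (15) has absolute value at most $\kappa_v^{\delta L}\prod_i|D_i|_v^{-\alpha_i}$. Hence
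$$\log\Delta_v\le M\delta L\log\kappa_v+\sum_{\rm columns}\sum_i\alpha_i\log|D_i|_v^{-1}.$$
These upper bounds are nonnegative. Their weighted sum over all finite places is at most $C\delta ML$, because $\sum_i\alpha_i\log D_i\le6\delta L$ for each column.

For archimedean $v$, use the norm $\sum|f_{s,\beta}|_v(2\kappa_v)^{-|s|}$. Each of the at most $3\delta L$ factors in (15) has norm at most $C$. So every entry is at most $e^{C\delta L}$, and $\Delta_v\le M!\,e^{C\delta ML}$. Finally $\log M!=o(ML)$ by (14). ∎

### 4.3 Places above $S$

**Lemma 10.** *If $v'$ is a place of $F'$ above $v\in S$, then*
$$\frac{\log\Delta_{v'}}{ML}\le-\frac{\theta(1-\theta)}{N_2}\sum_jc_{v,j}+C(\delta+\epsilon_m)+o(1).$$

*Proof.* Embed $F'$ in $\mathbb C_v$ over $F$ by means of $v'$, and drop the index $v$. Put $c_{r+1}=0$. After rescaling, $\|\eta_i\|=1$, and (2) gives
$$|\eta_i(\gamma_j)|\le C_1e^{-c_jw_i}\tag{17}$$
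with a constant $C_1\ge1$. Write $x\lesssim y$ for $x\le e^{(C\delta+o(1))L}y$.

Let $\mathcal W$ be the $\mathbb C_v$-span of the $M$ chosen monomials, normed by the largest coefficient. Take $\mathcal P$ from Lemma 7(b). For $P\in\mathcal W$ and $p_0\in\mathcal P$, put
$$\Phi(z,u)=P\bigl(\Theta_{p_0}(z),\,\boldsymbol\eta(z)+u\bigr)=\sum_s\phi_s(u)z^s .$$
If $\|P\|\le1$, then Lemma 6(c) and $|\alpha|\le\delta L$ give
$$|\Phi|\lesssim1\qquad\text{for }\ \|z\|\le4\rho,\ \ \|u\|\le(r+1)C_1.\tag{18}$$

*A subspace of small codimension.* Fix a positive integer $C_2\ge3c_1$. For $1\le k\le r$ put
$$U_k=\Bigl\{-K^{-1}\sum_{j>k}t_j\,\boldsymbol\eta(\gamma_j):\ t_j\in\mathbb Z,\ -K<t_j<K\Bigr\}\subset\mathbb C_v^m .$$
Define $\mathcal W_0\subset\mathcal W$ by the following linear conditions. For all $p_0\in\mathcal P$, all $k$, all $u^*\in U_k$ and all $|s|<C_2L$, the expansion of $\phi_s$ at $u^*$ contains no monomial $(u-u^*)^\beta$ with $w\cdot\beta<\theta_kL$.

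Since $|\mathcal P||U_k|\le CK^{N-k}$, the number of conditions is, for large $L$, at most
$$C\sum_{k=1}^rK^{N-k}\,\frac{\theta_k^mL^{d+m}}{m!\prod w_i}\le C\epsilon_mM.$$
The last inequality uses (14) and $\delta=m^{-2}$.

*The nested Schwarz lemma.* Let $P\in\mathcal W_0$ with $\|P\|\le1$. Write $p\in\Sigma$ as $p_0+\exp z_p$, as in Lemma 7(b), and put $\Phi_1=\sum_{|s|<C_2L}\phi_sz^s$. By (18) and Cauchy's inequalities,
$$|\Phi_1|\lesssim1,\qquad|\Phi-\Phi_1|\lesssim2^{-C_2L/2}\le e^{-c_1L}\tag{19}$$
for $\|z\|\le2\rho$ and $\|u\|\le(r+1)C_1$.

For $0\le k\le r$ and $c\ge0$, define
$$u^{(k)}=-K^{-1}\sum_{j>k}t_j\,\boldsymbol\eta(\gamma_j),\qquad\mathbb D_k(c)=\bigl\{u:\ |u_i-u_i^{(k)}|\le(k+1)C_1e^{-cw_i}\text{ for all }i\bigr\}.$$
Thus $u^{(0)}=-\boldsymbol\eta(z_p)$, $u^{(r)}=0$, and $u^{(k)}\in U_k$ for $k\ge1$. Since $|t_k/K|_v\le1$, (17) gives
$$\mathbb D_{k-1}(c_k)\subset\mathbb D_k(c_k).$$
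For fixed $z$, the vanishing imposed at $u^{(k)}$ gives
$$\sup_{\mathbb D_k(c_k)}|\Phi_1|\le e^{-\theta_k(c_k-c_{k+1})L}\sup_{\mathbb D_k(c_{k+1})}|\Phi_1|.$$
For finite $v$, this follows from the formula for the Gauss norm. For archimedean $v$, take $u^{(k)}+y\in\mathbb D_k(c_k)$ and apply Schwarz's lemma to
$$\zeta\longmapsto\Phi_1\bigl(z,\,u^{(k)}+(\zeta^{w_i}y_i)_i\bigr)\qquad\text{on }|\zeta|\le e^{c_k-c_{k+1}}.$$
This function vanishes to order at least $\theta_kL$ at $0$.

Alternate these inclusions and inequalities for $k=1,\dots,r$. The last polydisc, $\mathbb D_r(0)$, is the one in (19). Put
$$\Psi=\sum_{k=1}^r\theta_k(c_k-c_{k+1})\le c_1 .$$
We obtain
$$|\Phi|\lesssim e^{-\Psi L}\qquad\text{for }\ \|z\|\le2\rho,\ \ u\in\mathbb D_0(c_1).\tag{20}$$

*The determinant.* At $p$, use the lift $t^{-1}\Theta_{p_0}(z_p+z)$, where the normalizing scalar satisfies $\frac12\le|t|\le2$. Then the row $(p,s,\beta)$ sends $P$ to
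$$t^{-2\delta L}\,[z^su^\beta]\ \Phi(z_p+z,\ u^{(0)}+u).$$
Divide this row by a scalar of absolute value $e^{c_1w\cdot\beta}$. For finite $v$, use a scalar within a factor $2$ of that size; the difference is absorbed in $\lesssim$.

Apply Cauchy's inequalities with radius $\rho$ in $z$ and radii $C_1e^{-c_1w_i}$ in $u_i$. By (18), every rescaled row is $\lesssim1$ on the unit ball of $\mathcal W$. By (20), it is $\lesssim e^{-\Psi L}$ on the unit ball of $\mathcal W_0$.

Change the basis of $\mathcal W$ so that it contains a basis of $\mathcal W_0$. For archimedean $v$, use a unitary matrix. For finite $v$, use a matrix invertible over the valuation ring, obtained by Gaussian elimination with largest pivots. Expanding the determinant gives
$$\frac{\log\Delta_{v'}}{ML}\le c_1\bar\beta-(1-C\epsilon_m)\Psi+C\delta+o(1).$$
Finally, $\bar\beta\le\theta$ and (12) give
$$\Psi-c_1\bar\beta\ge\sum_k(\theta_k-\theta)(c_k-c_{k+1})\ge\frac{\theta(1-\theta)}{N_2}\sum_kk(c_k-c_{k+1})=\frac{\theta(1-\theta)}{N_2}\sum_kc_k .$$
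This proves the lemma. ∎

### 4.4 Conclusion

Combine (16) with Lemmas 9 and 10, using $\sum_{v'|v}n_{v'}=n_v$. Divide by $ML$ and let $L\to\infty$. By (14), assumption $(*_m)$ implies
$$\frac{\theta\bar c}{N_2}\,(1-\theta)\le1-\frac{\theta m}{m+d+1}+C(\delta\log K+\delta+\epsilon_m),$$
where $C$ is independent of $m$ and of the $\eta_i$.

As $m\to\infty$, the right side tends to $1-\theta$. By (11), the left side is a fixed number larger than $1-\theta$. So $(*_m)$ is false for large $m$, and Theorem 1 follows. ∎

## 5. Proofs of the corollaries

**Corollary 2.** Use induction on $d$. By Northcott's theorem, the forms of bounded height are finite in number up to scaling, so they only affect $c$. This settles $d=1$, where all forms have height $1$.

In general, by Theorem 1 it remains to treat forms $\eta$ that vanish on the Lie algebra of one fixed nonzero connected subgroup. Being defined over $F$, such an $\eta$ also vanishes on the Lie algebra of the $F$-subgroup $G'$ generated by the conjugates of that subgroup. So $\eta$ descends to $G/G'$, with comparable norm and height. Passing to $G/G'$ and the images of $\Gamma$ and $\gamma$ does not increase $N$. The induction hypothesis applies. ∎

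**Corollary 3.** Let $J$ be the generalized Jacobian of the smooth completion of $X$, for a modulus that is a large multiple of the boundary. Let $\varphi:X\to J$ be the canonical map sending the initial point of $\gamma$ to $0$. Both are defined over $\mathbb Q$, each $\omega_j$ is the pull-back of an invariant form over $\mathbb Q$, and $b(J)=n$ [Se2, Ch. V].

Lifting $\varphi\circ\gamma$ to the Lie algebra gives a logarithm $\tilde\gamma$ of a point $g\in J(\mathbb Q)$. Take $G=\mathbb G_a\times J$ and $\Gamma=\mathbb Z\cdot(1,g)$, so that $N=n+1$. Then $I=\eta(1,\tilde\gamma)$, where $\eta$ has bounded denominators and $H(\eta)\ll\|\eta\|_\infty\ll B$. Corollary 2 gives
$$|I|\gg\|\eta\|_\infty^{1-N-\varepsilon}\gg B^{-n-\varepsilon}.$$
If $\gamma$ is closed and $b_0=0$, take instead $G=J$ and $\Gamma=0$, so that $N=n$. ∎

**Corollary 4.** Take $F=\mathbb Q(i)$, let $S$ consist of its archimedean place, and let $G=\mathbb G_a^{n+1}\times\mathbb G_m$. With $e_0,\dots,e_n$ the standard basis, put
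$$\gamma_0=(2ie_0,\,2\pi i),\qquad\gamma_j=(e_j,\,\log a_j)\quad(1\le j\le n).$$
Let $\Gamma$ be generated by their exponentials. Then $N=n+2$.

Suppose the first inequality has infinitely many solutions $q$. Let $p_j$ be the integer nearest to $q\lambda_j$, and put $\eta(x,z)=qz-\sum p_jx_j$. Then $H(\eta)\ll q$, and $H(\eta)\to\infty$ because $\pi$ is irrational. The left side of (1) is $O(q^{-N-\varepsilon})$. By Theorem 1, applied with $\varepsilon/2$, infinitely many of these forms vanish on the Lie algebra of one nonzero connected subgroup.

This subgroup does not contain $\mathbb G_m$, since $q\ne0$. So it contains a line of $\mathbb G_a^{n+1}$. Hence the integers $p_j$ satisfy a fixed nontrivial linear relation, which we may take to be rational. Dividing by $q$ and letting $q\to\infty$ gives a rational relation among the $\lambda_j$. This is impossible, because the $a_j$ are multiplicatively independent and $e^\pi$ is transcendental.

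The transference theorem of Schmidt and Wang [SW] states that finiteness for the first inequality for all $\varepsilon>0$ is equivalent to finiteness for the second for all $\varepsilon>0$. ∎

**Corollary 5.** Let $F\subset\mathbb C$ be a Galois number field containing $\xi$ and $i$, with $\mathbb Q$-basis $a_1,\dots,a_D$. Take $G=\mathbb G_a\times\mathbb G_m^D$, and let $\Gamma$ be generated by the points $(a_j;1,\dots,1)$. Then $N=2D$. For a reduced fraction $p/q\ne0$ near $\xi\pi$, put
$$\eta(x,z)=px-q\sum_ja_jz_j .$$
Then $H(\eta)\asymp q$. Every nonzero connected subgroup of $G$ contains $\mathbb G_a$ or a one-dimensional subtorus. Since $pq\neq0$ and the $a_j$ are linearly independent over $\mathbb Q$, the form $\eta$ vanishes on the Lie algebra of none of them.

Let $S$ be the set of archimedean places, and let $v\in S$ be given by an embedding $\iota:F\to\mathbb C$. Its image is $F$. For $f\in F$, there is a unique $t\in\mathbb Q^D$ with $2i\sum_j\iota(a_j)t_j=\xi f$. Then $\gamma=(f,2\pi i\,t)$ lies in $T_v$, and
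$$\eta(\gamma)=f\,(p-q\xi\pi).$$
Letting $f$ run through a basis of $F$ gives $D$ independent vectors at each $v\in S$. Theorem 1 yields $|\xi\pi-p/q|^D\gg q^{-2D-\varepsilon}$ for large $q$. So $\mu(\xi\pi)\le2$, and Dirichlet's theorem gives equality. ∎

**The Schmidt–Schlickewei theorem.** For $v\in S$, let $L_{v,1},\dots,L_{v,d}$ be linearly independent forms with coefficients in $F$. Write $L_{v,j}(\eta)=\eta(\gamma_{v,j})$ with $\gamma_{v,j}\in F^d$. Let $a_1,\dots,a_D$ be a $\mathbb Q$-basis of $F$.

Apply Theorem 1 to $G=\mathbb G_a^d$, $\Gamma=\mathcal O_F^d$ and the $N=dD$ vectors $a_k\gamma_{v,j}$. Up to a constant factor, the left side of (1) is the $D$-th power of
$$\Pi(\eta)=\prod_{v\in S}\prod_{j=1}^d\bigl(|L_{v,j}(\eta)|_v/\|\eta\|_v\bigr)^{n_v}.$$
So the solutions of $\Pi(\eta)\le H(\eta)^{-d-\varepsilon}$ lie in finitely many proper subspaces. This is the Subspace Theorem [BG, §7.2], which was not used anywhere above.
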